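# Odd Khovanov homology is the cohomology of a line bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that integral reduced odd Khovanov homology is the coherent cohomology of a single line bundle, given by the Goeritz matrix, on a projective scheme built from the cuspidal cubic. Varying the cubic deforms odd Khovanov homology, as a link invariant, over $\mathbb Z[a_1,a_2,a_3,a_4,a_6]$. Smooth cubics give an odd Lee theory over every field. For alternating links, the Jones polynomial counts generators of a module of weak Jacobi forms. The nodal cubic leads to elementary concordance invariants of all knots, which equal the Heegaard Floer correction terms for alternating knots.

## 1. Introduction

Odd Khovanov homology [ORS] is defined by a cube of exterior algebras with a delicate choice of signs. Two basic questions are what intrinsic object this cube computes, and what replaces Lee's deformation and Rasmussen's invariant.

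**Previous work.** On the first question, Necheles and Wehrli [NW] explained the $\mathfrak{gl}(1|1)$-action on the annular theory through an odd Temperley–Lieb category. Schelstraete and Vaz [SV] gave a construction from higher representation theory. A description by coherent sheaves was known for the even theory [CK].

On the second question, Migdail and Wehrli [MW], who proved functoriality up to sign, remark that "there is no obvious odd Lee homology". The closest result is due to Daemi [Da]. Using abelian gauge theory, he constructed a spectral sequence from odd Khovanov homology to the plane Floer homology of the branched double cover $\Sigma(L)$, and announced concordance invariants. His theory was recently used to compute the odd invariant of 2-knots [SVZ]. Qiu and Ye [QY] constructed the integral spectral sequence to $\widehat{HF}$ conjectured in [ORS]. The concordance invariants of [DLS] use the odd complex together with a deformation of the even one.

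**Results.** Let $R=\mathbb Z[a_1,a_2,a_3,a_4,a_6]$, with $a_n$ of *weight* $n$. Let $C$ be the projective cubic
$$y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6 .$$
For a finite set $V$ we construct a flat projective $R$-scheme $X_V$. It compactifies the space of $V$-tuples of smooth points of $C$ modulo translation.

If $V$ is the set of black regions of a connected diagram $D$ of $L$, the Goeritz matrix defines a line bundle $\mathcal L_D$ on $X_V$. Let $\mathcal E(L)$ be $R\Gamma(X_V,\mathcal L_D)$, with the shifts specified in §3. It has a cohomological degree $i$ and a weight $k$. Write $\overline{Kh}{}_{\rm odd}^{\,h,j}$ for reduced odd Khovanov homology, with the unknot in bidegree $(0,0)$.

**Theorem A.** *$\mathcal E(L)$ is a bounded complex of finitely generated graded free $R$-modules whose homotopy type is an invariant of the oriented link $L$.*

1. *(Cusp.) Setting all $a_n=0$ gives*
$$H^{i,k}(\mathcal E(L)\otimes_R\mathbb Z)\cong\overline{Kh}{}_{\rm odd}^{\,i-k,\,-2k}(L;\mathbb Z).$$
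2. *(Smooth cubics.) Let $R\to F$ define an elliptic curve over a field, and let $\det L\ne0$. Then $H^*(\mathcal E(L)\otimes_RF)$ has dimension $\det L$ and lies in degree $\sigma(L)/2$.*
3. *(Node.) If $\det L\neq0$, the base change of $\mathcal E(L)$ to the Tate curve is a sum of $\det L$ explicit lattice complexes (Proposition 6.1).*

This gives an odd counterpart of the knight-move pairing.

**Corollary B.** *Let $\det L\ne0$ and let $F$ be a field. Choose $N\in\{3,4,6\}$ invertible in $F$. Then $\overline{Kh}_{\rm odd}(L;F)$ has a homogeneous basis consisting of $\det L$ elements on the diagonal $j-2h=-\sigma(L)$, together with pairs whose bidegrees differ by $(Nm+1,\,2Nm)$ for integers $m\geq1$.*

For $F=\mathbb F_2$ this concerns ordinary reduced Khovanov homology. For example, $T(3,4)$ has generators in bidegrees $(0,6)$, $(2,10)$, $(3,12)$, $(4,12)$, $(5,16)$, and the first and fourth form a pair.

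**Theorem C.** *Let $G=(V,E)$ be a connected loopless multigraph with Tutte polynomial $T_G$. Give $\mathbb Z^V/\mathbb Z(1,\dots,1)$ the form $Q(x)=\sum_{uv\in E}(x_u-x_v)^2$. The weak Jacobi forms of index $Q$ form a free $\mathbb C[E_4,E_6]$-module whose generators have weights $k_1,k_2,\dots$ given by*
$$\sum_n t^{k_n}=t^{|V|-|E|-1}\,T_G(t^{-1},t).$$

For planar $G$, the right side is the Jones polynomial of the associated alternating link evaluated at $-t^{\pm1}$, up to a signed monomial. Every positive definite integral lattice of rank at most three arises from some $G$, because it has an obtuse superbase [CS]. The weights in rank two were found by Wang and Williams [WW].

**Theorem D.** *Every knot $K$ has an invariant $d_K\colon H_1(\Sigma(K))\to\mathbb Q$, well defined up to isometry of the linking form. It is a min-max value of an explicit piecewise linear function read from any diagram, and it has these properties.*

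1. *It is additive under connected sum and changes sign under mirroring.*
2. *$K\mapsto d_K(0)$ is a homomorphism on the smooth concordance group. It is nonzero on a topologically slice knot.*
3. *If $K$ is smoothly slice, then $d_K$ vanishes on a metabolizer of the linking form.*
4. *If $K$ is alternating, then $d_K$ is the Ozsváth–Szabó correction term of $\Sigma(K)$, oriented to bound its positive definite Goeritz form.*

The proof of (1)–(3) uses only finite-dimensional topology. I do not prove that $d_K$ equals the Heegaard Floer correction term for all knots, and I do not construct cobordism maps on $\mathcal E$.

**Borrowed ideas.** Lekili and Perutz [LPe] showed that Weierstrass cubics classify the $A_\infty$-structures on the Floer algebra of the punctured torus, which suggested the ring $R$. Line bundles defined by linking matrices on powers of an elliptic curve appear in [GKMP]. Section 2 adapts Knudsen's stabilization [Kn]; compare [LPo]. Sections 6 and 7 adapt Némethi's lattice cohomology [Né] and Viterbo's min-max values [Vi].

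## 2. The schemes $X_V$

Put $B=\operatorname{Spec}R$. Giving $x,y$ weights $2,3$ defines a $\mathbb G_m$-action on $C$. The shift $\langle n\rangle$ raises weights by $n$, and $[-1]$ raises degrees by one. The section at infinity $o$ has local equation $t=-x/y$, of weight $-1$. Hence
$$\mathcal O(o)|_o=\mathcal O_o\langle1\rangle,\qquad R\Gamma(C,\mathcal O(o))=R,\qquad R\Gamma(C,\mathcal O)=R\oplus R\langle1\rangle[-1].\tag{2.1}$$

The smooth locus $C^\circ$ is a commutative group scheme over $B$. For a finite nonempty set $V$, put $X_V^\circ=(C^\circ)^V/C^\circ$ and $\delta_{uv}(z)=z_u-z_v$.

**Definition.** $X_V$ is the normalization of the closure of $X_V^\circ$ in $C^{V\times V}$, embedded by the maps $\delta_{uv}$.

The $\mathbb G_m$-action, the maps $\delta_{uv}$, and the forgetful maps for subsets of $V$ all extend to $X_V$.

A *genus one family* is a flat projective morphism of Noetherian schemes whose fibres are Gorenstein curves with $\omega\cong\mathcal O$ and $h^0(\mathcal O)=1$. A *Cartier section* is a section whose image is a Cartier divisor. Such a section lies in the smooth locus.

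**Proposition 2.1.**

(a) *$X_V$ is flat and projective over $B$, with Gorenstein fibres. The open set $X_V^\circ$ is dense in each fibre.*

(b) *Let $W=V\setminus\{v\}$ be nonempty. Then $\pi\colon X_V\to X_W$ is a genus one family. For $w\in W$, the subscheme $Z_{vw}=\delta_{vw}^{-1}(o)$ is the image of a Cartier section $p_w$, and $\delta_{vu}p_w=\delta_{wu}$ for $u\in W$.*

(c) *The map $\rho=(\pi,\delta_{vw})\colon X_V\to X_W\times_BC$ satisfies $R\rho_*\mathcal O=\mathcal O$.*

**Lemma 2.2.** *Let $Y\to S$ be a genus one family and $s$ any section. There are a genus one family $Y'\to S$, a projective $S$-morphism $\kappa\colon Y'\to Y$, and a $\kappa$-ample Cartier section $s'$ lifting $s$. The map $\kappa$ is an isomorphism except over points of $s(S)$ where $Y\to S$ is not smooth.*

*Proof.* Let $I$ be the ideal of $s$. Gorenstein duality gives $R\mathcal Hom(\mathcal O_s,\mathcal O_Y)=N[-1]$ for a line bundle $N$ on $s$. Thus $R\mathcal Hom(I,\mathcal O)=I^\vee$, and
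$$0\to\mathcal O\to I^\vee\to N\to0$$
is exact. Put $A=\operatorname{Sym}I^\vee$ and $Y'=\operatorname{Proj}A$. Then $\kappa$ is an isomorphism wherever $I$ is invertible.

Locally choose $\varphi\in I^\vee$ lifting a generator of $N$. Then
$$A=\mathcal O[u,f]/(af-\varphi(a)u:\ a\in I),$$
where $u$ represents the inclusion $I\subset\mathcal O$ and $f$ represents $\varphi$.

The element $u$ is a nonzerodivisor. Indeed, suppose that in $\mathcal O[u,f]$ we have
$$uh=\sum_j(\alpha_jf-\varphi(\alpha_j)u)\,(g_j(f)+ug_j'),\qquad \alpha_j\in I.$$
Setting $u=0$ gives $\sum\alpha_jg_j=0$. Applying $\varphi$ coefficientwise gives $\sum\varphi(\alpha_j)g_j=0$. So $h=\sum(\alpha_jf-\varphi(\alpha_j)u)g_j'$, which vanishes in $A$.

We therefore have exact sequences $0\to A_{n-1}\to A_n\to N^n\to0$ for $n\ge1$. So $Y'$ is flat over $S$, and $\{u=0\}$ is a Cartier section $s'$ with $\mathcal O(s')=\mathcal O(1)$.

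Locally $Y'\subset\mathbb P^1_Y$, so $R^1\kappa_*\mathcal O(n)=0$ for $n\ge-1$. The equality $\kappa_*\mathcal O(n)=A_n$ holds for large $n$. By the exact sequences it holds for all $n\geq0$. Consequently
$$R\kappa_*\mathcal O(1)=I^\vee,\qquad R\kappa_*\mathcal O=\mathcal O,\qquad R\kappa_*\mathcal O(-1)=I.$$

The middle isomorphism is adjoint to a map $\gamma\colon\mathcal O_{Y'}\to\kappa^!\mathcal O_Y$. By duality, $R\kappa_*(\gamma(n))$ is the multiplication pairing
$$R\kappa_*\mathcal O(n)\to R\mathcal Hom(R\kappa_*\mathcal O(-n),\mathcal O).$$
For $n=0$ and $n=1$ this is the identity of $\mathcal O$ and of $I^\vee$, respectively. Since $\mathcal O$ and $\mathcal O(-1)$ generate the derived category of $\mathbb P^1$ over an affine base, $\gamma$ is an isomorphism.

The relative dualizing complex of $Y'/S$ is thus $\kappa^*\omega_{Y/S}[1]$. So the fibres are Gorenstein curves with trivial dualizing sheaf. Finally, $R\kappa_*\mathcal O=\mathcal O$ and base change give $h^0(\mathcal O)=1$ on each fibre. ∎

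*Proof of Proposition 2.1.* We construct genus one families $Y_{n+1}\to Y_n$ with Cartier sections $p_1,\dots,p_n$ that together meet every component of every fibre. Start with $Y_1=B$, $Y_2=C$ and $p_1=o$. To obtain $Y_{n+2}$, apply Lemma 2.2 to $Y_{n+1}\times_{Y_n}Y_{n+1}\to Y_{n+1}$ and its diagonal section. The old sections lift because they lie in the smooth locus, and we put $p_{n+1}=s'$.

Inductively, $Y_n$ contains $X^\circ_n=X^\circ_{\{1,\dots,n\}}$ as an open set. Over it, $Y_{n+1}$ is the constant family $C$, with $p_w=z_w-z_1$. Flat maps send generic points to generic points, so $X_n^\circ$ is dense in each fibre over $B$. It is the whole fibre where $C$ is smooth. Its complement therefore has codimension at least two. As $Y_n$ is Gorenstein, it is normal.

Fix $w\le n$. The functions $x\circ\delta_{n+1,w}$ and $y\circ\delta_{n+1,w}$ extend by normality to sections $x$ of $\mathcal O(2p_w)$ and $y$ of $\mathcal O(3p_w)$. Their restrictions to $p_w\cong Y_n$ are nonvanishing on $X_n^\circ$, hence everywhere. So $[x:y:1]$ defines a morphism $\rho\colon Y_{n+1}\to Y_n\times_BC$. It has $\rho^{-1}(o)=p_w$, because $x/y$ is a local equation of both $o$ and $p_w$.

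Serre duality gives $H^1(\mathcal O(mp_w))=0$ on each fibre for $m\ge1$. By induction on $m$, the direct image of $\mathcal O(mp_w)$ has basis $x^ay^b$ with $b\le1$ and $2a+3b\le m$. The same holds for $\mathcal O(mo)$ on $Y_n\times_BC$. Since $\mathcal O(o)$ is relatively ample, $R\rho_*\mathcal O=\mathcal O$.

Thus every $\delta_{uv}$ extends to $Y_{n+1}$. A fibre component that meets $p_w$ is not contracted by $\delta_{n+1,w}$. By induction, $Y_n\to C^{n\times n}$ is finite. Since $Y_n$ is normal, $Y_n=X_{\{1,\dots,n\}}$.

Ordering $V$ with $v$ last now proves (a)–(c). The identity $\delta_{vu}p_w=\delta_{wu}$ holds because it holds on $X_W^\circ$. ∎

## 3. The link invariant

Put $\mathcal L_{uv}=\delta_{uv}^*\mathcal O(o)\cong\mathcal L_{vu}$, so that $\mathcal L_{uu}=\mathcal O\langle1\rangle$. Let
$$\mathcal K_{uv}=L\delta_{uv}^*\mathcal O_o=[\mathcal L_{uv}^{-1}\to\mathcal O]$$
be the Koszul complex. If $u\ne v$, it resolves the structure sheaf of $Z_{uv}\cong X_{V/(u=v)}$. If $u=v$, it is $\mathcal O\oplus\mathcal O\langle-1\rangle[1]$.

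**Lemma 3.1.** *Let $\pi\colon X_V\to X_W$ forget $v$. Let $a,b,c\in W$, not necessarily distinct, and let $\mathcal M$ be an equivariant line bundle. Then*
$$\begin{aligned}
R\pi_*\mathcal L_{va}&=\mathcal O,\\
R\pi_*(\mathcal L_{va}\mathcal L_{vb}^{-1})&=\mathcal K_{ab}\langle1\rangle[-1],\\
R\pi_*(\mathcal L_{va}\mathcal L_{vb}\mathcal L_{vc}^{-1})&=\mathcal L_{ab}\mathcal L_{ac}^{-1}\mathcal L_{bc}^{-1}\langle1\rangle,\\
R\pi_*(\mathcal M^{-1})&=(R\pi_*\mathcal M)^\vee\langle1\rangle[-1].
\end{aligned}$$

*Proof.* Proposition 2.1(c) and (2.1) give the first formula. They also give $R^1\pi_*\mathcal O=\mathcal O\langle1\rangle$. Since $\omega_\pi$ is fibrewise trivial, it equals $\mathcal O\langle-1\rangle$, and duality gives the fourth formula.

Restricting $\mathcal L_{va}$ to $p_b$ shows that the second direct image is the fibre of the canonical section $\mathcal O\to\mathcal L_{ab}$. This fibre is $\mathcal K_{ab}\otimes\mathcal L_{ab}[-1]=\mathcal K_{ab}\langle1\rangle[-1]$.

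For the third formula, put $\mathcal W=R\pi_*(\mathcal L_{va}\mathcal L_{vb})$. Restriction to $p_a$ exhibits it as a vector bundle in an exact sequence
$$0\to\mathcal O\to\mathcal W\to\mathcal L_{ab}\langle1\rangle\to0 .$$
We need the fibre of the evaluation map $\mathcal W\to\mathcal L_{ac}\mathcal L_{bc}$ at $p_c$.

This map is surjective. At a point of $X_W$ where $p_c$ differs from $p_a$ and $p_b$, the section $1$ has nonzero image. At a point where $p_c=p_a$, it agrees with the surjection above, and the case $p_c=p_b$ is symmetric. Its kernel is therefore the line bundle $\det\mathcal W\otimes(\mathcal L_{ac}\mathcal L_{bc})^{-1}$. ∎

Checkerboard colour a plane diagram $D$, with the unbounded region white. Its Tait graph $G=(V,E)$ has a vertex for each black region and an edge for each crossing. Put $\epsilon_e=+1$ if the $0$-resolution at $e$ joins the black corners, and $\epsilon_e=-1$ otherwise.

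Let $\nu$ be the total first Betti number of the black regions; it is zero when $D$ is connected. Put $r=|V|-\nu-1$ and $\epsilon=\sum\epsilon_e$, and let $\mathrm{wr}$ be the writhe. Define
$$\mathcal L_D=\bigotimes_{e=uv}\mathcal L_{uv}^{\epsilon_e},\qquad i_0=\frac r2-\frac{\epsilon-\mathrm{wr}}4,\qquad k_0=\frac r2+\frac{\epsilon+3\,\mathrm{wr}}4,$$
$$\mathcal E(D)=R\Gamma(X_V,\mathcal L_D)\otimes(R\oplus R\langle-1\rangle[1])^{\otimes\nu}\,\langle-k_0\rangle[i_0].$$
The gradings may be half-integers.

By flatness and projectivity, $\mathcal E(D)$ is perfect and commutes with base change. It has a finite graded free model, unique up to homotopy equivalence.

**Invariance.** The Reidemeister moves act on Tait graphs as in the table. The projection formula and Lemma 3.1 show that each move changes the unshifted complex only by the increase in degree and weight shown in the last column.

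| Move | Change in $(r,\epsilon,\mathrm{wr})$ | Change in $(i,k)$ |
|---|---|---|
| add a loop of sign $\pm$ | $(0,\pm1,\pm1)$ | $(0,\pm1)$ |
| add a pendant $+$ edge | $(1,1,-1)$ | $(0,0)$ |
| add a pendant $-$ edge | $(1,-1,1)$ | $(1,1)$ |
| add parallel edges $+,-$ | $(0,0,0)$ | $(0,0)$ |
| cut a black region and insert series edges $+,-$ | $(2,0,0)$ | $(1,1)$ |
| triangle to star $(+,+,-)$ | $(1,2,0)$ | $(0,1)$ |
| triangle to star $(-,-,+)$ | $(1,-2,0)$ | $(1,0)$ |

In the series move, the factor $\mathcal K_{ab}$ identifies the vertices $a$ and $b$ if they differ. If $a=b$, it accounts for the change in $\nu$. In every row, the last column equals the change in $(i_0,k_0)$. Hence $\mathcal E(D)$ is a link invariant. ∎

**Example.** The left-handed trefoil has a graph with two vertices and three positive edges. So $X_V=C$ and $\mathcal L_D=\mathcal O(3o)$. The sections $1,x,y$ have normalized weights $1,3,4$. They give the three terms of the Jones polynomial $t^{-1}+t^{-3}-t^{-4}$.

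## 4. The cuspidal fibre

We prove Theorem A(1). Take $D$ connected and orient the edges of $G$. For an edge $e$ with boundary $\partial e=u-v$, write $\delta_e,\mathcal L_e,\mathcal K_e$ for $\delta_{uv},\mathcal L_{uv},\mathcal K_{uv}$.

Let $X=X_V\otimes_R\mathbb Z$. The smooth locus of $y^2=x^3$ is the additive group $\operatorname{Spec}\mathbb Z[t]$.

### 4.1. The vertices of the cube

Regard $S\subset E$ as a spanning subgraph, and consider the graded-commutative ring
$$M(S)=H^*\Big(X,\bigotimes_{e\in S}\mathcal K_e\Big).$$
For $e\notin S$, the map $\mathcal O\to\mathcal O_o$ induces $a_e\colon M(S)\to M(S\cup e)$. The extension
$$0\to\mathcal O\to\mathcal O(o)\to\mathcal O_o\langle1\rangle\to0$$
gives a morphism $b\colon\mathcal O_o\langle1\rangle\to\mathcal O[1]$. It induces an odd, $M(S)$-linear map $b_e\colon M(S\cup e)\to M(S)$.

On $C^\circ$, resolve $\mathcal O_o$ by the Koszul complex with $d\zeta=t$. We fix the sign of $b$ so that it is $\partial/\partial\zeta$ there.

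**Lemma 4.1.** *There are isomorphisms*
$$M(S)=\textstyle\bigwedge\widetilde H_0(S)\otimes\bigwedge H_1(S),$$
*where $\widetilde H_0$ has degree and weight $1$, and $H_1$ has degree and weight $-1$. The map $a_e$ is induced by inclusion of graphs. If $e$ is a bridge of $S\cup e$, then $b_e$ is multiplication by $\partial e$. Otherwise it is contraction with the cocycle $e^*$ that reads the coefficient of $e$.*

*Proof.* Let $\xi=b(1)$, a generator of $H^1(C,\mathcal O)$. Iterating Proposition 2.1(c) shows that $H^*(X_V,\mathcal O)$ is the exterior algebra over $R$ on the classes $\delta_{uv}^*\xi$, with $v$ fixed and $u\ne v$.

The relation $\delta_{uv}^*\xi+\delta_{vw}^*\xi=\delta_{uw}^*\xi$ holds on the generic fibre, which is an abelian variety. It therefore holds over $R$. This proves the description of $M(\emptyset)$, with $\delta_e^*\xi=\partial e$.

For a spanning forest $S_0$ of $S$, successive restriction to divisors shows that $\bigotimes_{S_0}\mathcal K_e$ resolves the structure sheaf of $Z_S=X_{V/S}\otimes_R\mathbb Z$. So $M(S)$ may be computed on any neighbourhood of $Z_S$.

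Use the neighbourhood $U_S=\bigcap_{e\in S}\delta_e^{-1}(C^\circ)$. There, $\bigotimes_S\mathcal K_e$ is the Koszul complex with $d\zeta_e=t\circ\delta_e$. If $\sum n_ee$ is a cycle of $S$, then $\sum n_e\,t\circ\delta_e=0$. Indeed, this holds on the open set of configurations of smooth points, which is dense in the Cohen–Macaulay scheme $X$.

Since $\mathbb Z^S=\mathbb Z^{S_0}\oplus H_1(S)$, the Koszul complex of $S$ is the tensor product of that of $S_0$ with $\bigwedge H_1(S)$. This gives $M(S)$ and $a_e$. The classes $\sum n_e\zeta_e$ do not depend on $S_0$.

If $e$ is a bridge, then $a_e$ is onto, so $b_e$ is determined by $b_e(1)=\partial e$. Otherwise $U_{S\cup e}$ is a neighbourhood of $Z_S$, and on it $b_e=\partial/\partial\zeta_e$. ∎

### 4.2. The spectral sequence

We have
$$\mathcal L_e^{-1}\simeq\operatorname{fibre}(\mathcal O\to\mathcal K_e),\qquad\mathcal L_e\simeq\operatorname{fibre}(\mathcal K_e\langle1\rangle\to\mathcal O[1]).$$
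Tensoring these two-step filtered complexes gives a spectral sequence converging to $H^*(X,\mathcal L_D)$.

Write $S_\pm$ for the edges of $S$ of each sign. Introduce odd variables $\theta_e$ of degree $1$ and weight $0$ for $e\in E_-$. Then
$$E_1=\bigoplus_S\Big(\prod_{e\in S_-}\theta_e\Big)M(S)\langle|S_+|\rangle,\qquad d_1=\sum_{e\in E_-}\theta_ea_e+\sum_{e\in E_+}b_e,\tag{4.1}$$
with the Koszul sign rule. The summand $S$ has filtration degree $p=|E_+\setminus S|+|S_-|$.

An element of degree $m$ in $M(S)$ has total degree $i=m+|S_-|$ and weight $k=m+|S_+|$. Hence
$$p=|E_+|+i-k.\tag{4.2}$$
Every differential preserves $k$ and raises $i$ by one, so only $d_1$ can be nonzero. Each pair $(i,k)$ occurs in one filtration degree, so there are no extension problems. It remains to identify (4.1) with the odd Khovanov complex.

### 4.3. The edge maps

The resolution of $D$ that joins the black corners exactly at $S$ is the boundary of a regular neighbourhood $N_S\subset S^2$ of the subgraph $S$. Exactly $p$ of its crossings are $1$-resolved.

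The reduced complex of [ORS, §4] assigns to this resolution the algebra $\bigwedge A_S$, where $A_S=\widetilde H_0(\partial N_S)$ is spanned by differences of circles. A merge induces the quotient map. A split induces left multiplication by the difference of the two new circles, ordered by an arrow at the crossing.

Mayer–Vietoris and Alexander duality give
$$A_S=\widetilde H_0(N_S)\oplus\widetilde H_0(S^2\setminus N_S)=\widetilde H_0(S)\oplus H^1(S).$$
Here $e^*$ corresponds to the face on the left of $e$ minus the face on its right. All the $A_S$ are quotients of $A=\widetilde H_0(V)\oplus H^1(G)$, compatibly with merges.

Put $u_e=\partial e$ for $e\in E_+$ and $u_e=e^*$ for $e\in E_-$. Choose the arrows so that every split at $e$ multiplies by $u_e$. Explicitly, the arrow in the $1$-resolution runs from the head to the tail of $e$ in the first case, and from its left to its right in the second.

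Let $A$ act on (4.1) by odd operators: $\widetilde H_0(V)$ by multiplication and $H^1(G)$ by contraction. By Lemma 4.1 these operators anticommute with $d_1$. So the right action $m\cdot\alpha=(-1)^{|m|}\alpha m$, for $\alpha\in A$, commutes with $d_1$.

The summand $S$ is free of rank one over $\bigwedge A_S$. A generator $g_S$ is the product of the $\theta_e$, $e\in S_-$, with a generator of the top exterior power of $H_1(S)$. By Lemma 4.1, a merge sends $g_S$ to $\pm g_{S'}$, and a split at $e$ sends it to $\pm g_{S'}\cdot u_e$.

Under the identifications $\alpha\mapsto g_S\cdot\alpha$, every edge map of (4.1) is therefore a sign times the edge map of [ORS].

### 4.4. The signs

We must check that these signs form an edge assignment in the sense of [ORS, Definition 1.1]. On a face whose composites are nonzero, the required condition follows from $d_1^2=0$.

The remaining faces are those of types X and Y, in which both paths are a split followed by a merge. We must show that the product of the four signs takes one value on all type X faces and the opposite value on all type Y faces.

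An edge that closes a cycle still does so after another edge is added. A bridge remains a bridge after another edge is deleted. So such a face involves one edge $e\in E_-$ and one edge $f\in E_+$. Its initial vertex is $T\cup f$, where $e$ and $f$ join the same two distinct components of $T$. Thus $\partial e=\lambda\,\partial f$ in $\widetilde H_0(T)$, with $\lambda=\pm1$.

Choose a cycle $z=e-\lambda f+(\text{edges of }T)$. The product of the four signs does not depend on the choice of generators, so take
$$g_{T\cup f}=g_T=g,\qquad g_{T\cup e}=\theta_eg,\qquad g_{T\cup e\cup f}=\theta_ezg .$$
The four edge maps are
$$g_{T\cup f}\mapsto u_f\,g_T,\qquad g_T\mapsto g_{T\cup e},\qquad g_{T\cup f}\mapsto-u_e\,g_{T\cup e\cup f},\qquad g_{T\cup e\cup f}\mapsto\lambda\,g_{T\cup e}.$$
The generators $g_T$ and $g_{T\cup e\cup f}$ have the same parity, so passing to the right action does not change the product of the signs. That product is $-\lambda$.

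The relevant part of $\partial N_T$ consists of two circles joined by the oriented arcs $e$ and $f$. Up to orientation-preserving homeomorphism of $S^2$, this configuration depends only on $\lambda$. Reversing one arrow exchanges types X and Y [ORS, proof of Lemma 2.3]. So $\lambda$ distinguishes the two types, as required.

The two resulting kinds of edge assignment give isomorphic homology [MW, Theorem 2]. Hence (4.1) computes reduced odd Khovanov homology.

### 4.5. The gradings

Let $n_\pm$ be the numbers of positive and negative crossings. The definitions in §3 give
$$k_0-i_0=|E_+|-n_-,\qquad 2k_0=r+|E_+|+n_+-2n_- .$$
By (4.2), the homological degree is $h=p-n_-=(i-i_0)-(k-k_0)$.

An element of $\bigwedge^\ell A_S$ has $m=\ell-b_1(S)$, so $\operatorname{rank}A_S-2\ell=r-|S|-2m$. Its quantum degree is
$$j=\operatorname{rank}A_S-2\ell+p+n_+-2n_-=-2(k-k_0).$$
This proves Theorem A(1). ∎

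## 5. Smooth cubics

For a signed graph, put $\Lambda=\mathbb Z^V/\mathbb Z(1,\dots,1)$. Write $x_e=x_u-x_v$ when $\partial e=u-v$, and let $Q(x)=\sum\epsilon_ex_e^2$. We also write $Q(x,y)$ for the bilinear form with $Q(x,x)=Q(x)$.

For a connected diagram, $Q$ is the Goeritz form and $|\det Q|=\det L$. In our conventions the Gordon–Litherland formula [GL] reads
$$\sigma(L)=-\operatorname{sign}Q+(\epsilon-\mathrm{wr})/2 .$$
Positive knots have negative signature.

*Proof of Theorem A(2).* Take $D$ connected. Then $X_V\otimes F$ is an abelian variety of dimension $r$. A product of $r$ of the classes $c_1(\mathcal L_e)$ has degree one if the edges form a spanning tree, and degree zero otherwise. Riemann–Roch and the matrix-tree theorem give $\chi(\mathcal L_D)=\det Q$.

The bundle $\mathcal A=\bigotimes_e\mathcal L_e$ is ample, with positive definite form $Q_0=\sum x_e^2$. The same calculation gives $\chi(\mathcal L_D\otimes\mathcal A^n)=\det(Q+nQ_0)$.

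Mumford's index theorem [Mu1, §16] says that a line bundle with $\chi\ne0$ has cohomology in only one degree, namely the number of positive roots of this polynomial in $n$. That number is the negative index $b^-(Q)$. Finally, $b^-(Q)-i_0=\sigma(L)/2$. ∎

*Proof of Corollary B.* Set all the $a_n$ except $a_N$ to zero. This gives a finite graded free complex over $F[a_N]$. Up to homotopy, it is a sum of single free modules and two-term complexes with differential $a_N^m$, $m\ge1$.

For $N=3,4,6$, the cubic at $a_N=1$ has discriminant $-27,-64,-432$ respectively, so it is smooth. By Theorem A(2), there are $\det L$ single summands, all in degree $\sigma/2$. Now set $a_N=0$ and apply Theorem A(1). ∎

A *weak Jacobi form* of weight $k$ and index $Q$ is a holomorphic function on $\mathbb H\times\Lambda_{\mathbb C}$ satisfying
$$\phi\Big(\frac{a\tau+b}{c\tau+d},\frac z{c\tau+d}\Big)=(c\tau+d)^ke^{\pi icQ(z)/(c\tau+d)}\phi(\tau,z),$$
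$$\phi(\tau,z+\lambda\tau+\mu)=(-1)^{Q(\lambda)+Q(\mu)}e^{-\pi i(Q(\lambda)\tau+2Q(\lambda,z))}\phi(\tau,z)$$
for all matrices in $SL_2(\mathbb Z)$ and all $\lambda,\mu\in\Lambda$. Its expansion in $q=e^{2\pi i\tau}$ must have no negative powers.

*Proof of Theorem C.* Give every edge the sign $+$, and allow loops for the moment. We claim that $R\Gamma(X_V,\mathcal L_G)$ is a free module in degree zero, with weight polynomial
$$P_G=t^{|V|-1}T_G(t^{-1},t).$$
For a tree it is $R$, by Lemma 3.1. A loop multiplies $P_G$ by $t$. If $e$ is neither a loop nor a bridge, the exact sequence
$$0\to\mathcal L_{G\setminus e}\to\mathcal L_G\to\mathcal L_{G/e}\langle1\rangle\to0$$
gives $P_G=P_{G\setminus e}+tP_{G/e}$. The claim follows by induction on $|E|$.

Now base change to $\mathbb C[a_4,a_6]=\mathbb C[E_4,E_6]$, obtaining $X'$. Let $\Omega\subset X'$ be the part of $X_V^\circ$ lying over $\mathbb C^2\setminus0$. It is smooth, and by Proposition 2.1(a) its complement has codimension at least two. So $X'$ is normal, and holomorphic sections over $\Omega$ extend to $X'$. By relative GAGA they are holomorphic sections over $\mathbb C^2$ of the free module just computed. The homogeneous ones are polynomial.

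Weierstrass uniformization, extended to $q=0$ by the Tate curve, gives a surjective local isomorphism
$$\mathbb C^*\times\{|q|<1\}\times(\mathbb C^*\otimes\Lambda)\to\Omega .$$
A section of weight $k$ is therefore a meromorphic function of $(\tau,z)$ that is elliptic in $z$ and modular of weight $k$. Its poles are bounded by $\sum_eZ_e$, including along $q=0$.

Let $\theta_1$ be the odd Jacobi theta function. The quotient $\vartheta=\theta_1(\tau,z)/\theta_1'(\tau,0)$ is a weak Jacobi form of weight $-1$ and index $x^2$. It has simple zeros exactly at the periods, and it equals $\sin(\pi z)/\pi$ at $q=0$. Multiplication by $\prod_e\vartheta(\tau,z_e)$ thus identifies sections of weight $k$ with weak Jacobi forms of weight $k-|E|$. ∎

## 6. The nodal fibre

The hyperplanes $x_u-x_v\in\mathbb Z$, for all $u\ne v$, triangulate $\Lambda_{\mathbb R}$. The simplices are unimodular and the vertex set is $\Lambda$.

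For any diagram $D$, put
$$\Lambda^\#=\{y\in\Lambda_{\mathbb R}:Q(y,\Lambda)\subset\mathbb Z\},$$
$$\mathcal C(D)=\{c\in\Lambda_{\mathbb R}:\ Q(x)-2Q(c,x)\in2\mathbb Z\text{ for all }x\in\Lambda\}.$$
Let $H(D)$ and $\mathcal S(D)$ be their respective quotients by $\Lambda+\operatorname{rad}Q$, where the radical is taken in $\Lambda_{\mathbb R}$. Then $H(D)$ is a finite group with linking form $Q$ mod $\mathbb Z$. The set $\mathcal S(D)$ is an $H(D)$-torsor with the involution $c\mapsto-c$.

Let $\beta(t)=\{t\}(1-\{t\})$, where $\{t\}$ is the fractional part. For $c\in\mathcal C(D)$ define
$$f_c(x)=Q(x-c)+\sum_e\epsilon_e\beta(x_e)-\tfrac14\operatorname{sign}Q .\tag{6.1}$$
The function $t^2+\beta(t)$ is the linear interpolation of $t^2$ between consecutive integers. So $f_c$ is affine on each simplex. Its values on $\Lambda$ lie in one rational coset of $2\mathbb Z$. In particular, its slopes along lattice vectors are even integers.

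**Proposition 6.1.** *Let $D$ be connected with $Q$ nondegenerate, and let $R\to F[[q]]$ define the Tate curve. In the simplicial chain complex $C_*(\Lambda_{\mathbb R};F[q^{\pm1}])$, take the $F[q]$-span of the chains*
$$q^{(f_c(0)-\min_\sigma f_c)/2}\,\sigma,$$
*with $\sigma$ in degree $r-\dim\sigma$. Let $CL(c)$ be its $q$-adic completion. Then*
$$R\Gamma(X_V\otimes F[[q]],\mathcal L_D)\simeq\bigoplus_{c\in\mathcal S(D)}CL(c).$$

*Proof.* Loops may be discarded. Mumford's construction [Mu2] attaches to the triangulation a regular formal scheme $\widetilde Y$, glued from affine charts $U_\sigma$. The ring of $U_\sigma$ is the completed span of the monomials $q^nz^m$, $m\in\Lambda^*$, with $n+m\ge0$ on $\sigma$. The quotient $Y=\widetilde Y/\Lambda$ is proper, with generic fibre $(\mathbb G_m\otimes\Lambda)/q^\Lambda$. For $|V|=2$ it is the Tate curve.

The functions $x_u-x_v$ define a map from $Y$ to a product of Tate curves. This map is finite, because each simplex is the full preimage of a cell of the product subdivision. So $Y$ algebraizes to the normalization of the closure of its generic fibre in that product. By Proposition 2.1(a), $X_V\otimes F[[q]]$ is normal, and it is finite over the same product with the same generic fibre. The two schemes therefore agree.

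The function $\Theta(z)=\sum(-1)^nq^{n(n-1)/2}z^n$ cuts out $o$ on the Tate curve. Its valuation function is $-\psi$, where $\psi$ interpolates $x(x-1)/2$ linearly between integers. Hence $\Gamma(U_\sigma,\mathcal L_D)$ is the completed span of the sections
$$q^nz^m\prod_e\Theta(z_e)^{-\epsilon_e}\quad\text{with}\quad n+m(x)+\sum_e\epsilon_e\psi(x_e)\ge0\ \text{ on }\sigma .$$

The equation $2Q(c,x)=\sum\epsilon_ex_e-2m(x)$ is a bijection between $m\in\Lambda^*$ and $c\in\mathcal C(D)$. It turns the inequality into $n+(f_c-f_c(0))/2\ge0$.

The cellular Čech complex, with $U_\sigma$ in degree $r-\dim\sigma$, resolves $\mathcal L_D$. Indeed, the charts containing a given point are indexed by the simplices containing a fixed simplex, and their duals form a closed cell. So $R\Gamma(Y,\mathcal L_D)$ is computed by the completed sum over pairs $(\sigma,c)$ modulo simultaneous translation by $\Lambda$. This group acts freely on $\mathcal C(D)$. Choosing one $c$ in each orbit gives the result. ∎

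This completes the proof of Theorem A.

## 7. Concordance

The complex $CL(c)$ records the superlevel sets of $f_c$. We now extract a number from these sets. This section uses (6.1), but no algebraic geometry. Homology has $\mathbb F_2$ coefficients.

### 7.1. Min-max values

Let $f$ be a function on a finite-dimensional real vector space $W$. Suppose that $f(x)-Q(x-c)$ is bounded and Lipschitz, for some point $c$ and some possibly degenerate quadratic form $Q$. Let $b^\pm$ be the positive and negative indices of $Q$, and put $U_a=\{f>a\}$.

A *test space* is an affine subspace $N$ of codimension $b^+$ on which $f$ is bounded above. For large $A$, intersection with $N$ defines a map
$$H_{b^+}(U_a,U_A)\to H_{b^+}(W,W\setminus N)=\mathbb F_2 .\tag{7.1}$$

Any two test spaces give the same map for large $A$. To see this, take $c=0$ and write $Q=|p|^2-|n|^2$, where $|n|$ may be a seminorm. A test space is the graph $p=\ell(n)$ of an affine map. The graphs of $s\ell$, for $0\le s\le1$, are then test spaces with a common bound.

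Define
$$m^+(f)=\sup\{a:\text{(7.1) is nonzero for all large }A\},\qquad m^-(f)=-m^+(-f).$$
These numbers are finite. A test space gives an upper bound for $m^+$, and large discs in a maximal positive subspace give a lower bound.

**Lemma 7.1.**

(a) *Let $\Pi$ be a subspace containing $c$, with $b^+(Q|_\Pi)=b^+-\operatorname{codim}\Pi$. Then $m^+(f)\le m^+(f|_\Pi)$. Equality holds if $\Pi$ is a hyperplane and every $U_a$ meets each side of $\Pi$ in a contractible set.*

(b) *Let $W\to W'$ be a linear surjection whose fibres meet every $U_a$ in convex sets. Suppose that the fibrewise maximum $f'$ is a function of the same kind, with the same $b^+$. Then $m^+(f)=m^+(f')$.*

(c) *If $Q$ is nondegenerate, then $m^+(f)=m^-(f)$. This common value is additive under direct sums.*

*Proof.* (a) A test space for $f|_\Pi$ is a test space for $f$. So (7.1) factors through the Gysin map, given by intersection with $\Pi$. This proves the inequality. In the hyperplane case $H_*(U_a\setminus\Pi,U_A\setminus\Pi)=0$, so the Gysin map is an isomorphism.

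(b) The projection $U_a\to U_a'$ maps an open set onto $U_a'$ with convex fibres. A partition of unity gives a section, so the projection is a homotopy equivalence. Test spaces pull back to test spaces.

(c) In the coordinates above, consider the flow $(e^sp,e^{-s}n)$. Since $f-Q$ is Lipschitz, $f$ increases along this flow at a rate of at least $1$ outside some ball. Choose a box $\mathcal B=\{|p|,|n|\le\rho\}$ containing that ball. Let $\partial_+=\{|p|=\rho\}$ and $\partial_-=\{|n|=\rho\}$ be the two parts of its boundary.

We claim that $m^+(f)$ is the supremum of the $a$ for which $\{f>a\}$ carries the generator of $H_{b^+}(\mathcal B,\partial_+)$. Given such a cycle, extend its boundary along the flow to obtain a class detected by (7.1). Conversely, given a class detected by (7.1), flow each point until $|n|\le\rho$, and discard the part outside $\mathcal B$. This proves the claim.

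Similarly, $m^-(f)$ is the infimum of the $a$ for which $\{f<a\}$ carries the generator of $H_{b^-}(\mathcal B,\partial_-)$.

Both quantities are continuous in the uniform norm on $\mathcal B$, so we may take $f$ smooth and $a$ generic. By Poincaré–Lefschetz duality, the classes carried by $\{f\ge a\}$ and by $\{f\le a\}$ are exact annihilators of each other in these two dual one-dimensional groups. So exactly one of the two generators is carried, and $m^+=m^-$.

Products of cycles show that $m^+$ is superadditive and $m^-$ is subadditive. Additivity follows. ∎

Put $d^\pm(D,c)=m^\pm(f_c)$. These depend only on the class of $c$ in $\mathcal S(D)$. They are rational, because the homotopy type of $U_a$ changes only at vertex values of $f_c$. Mirroring $D$ replaces $f_c$ by $-f_c$.

### 7.2. Reidemeister invariance

**Proposition 7.2.** *Up to isomorphism, the data consisting of $H(D)$ with its linking form, the torsor $\mathcal S(D)$ with its involution, and the functions $d^\pm$ depend only on the link. So does the number $\nu+\dim\operatorname{rad}Q$.*

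*Proof.* By mirroring, it suffices to treat $d^+$. Either third Reidemeister move follows from the other together with second moves. A kink with a black monogon cancels a kink with a white monogon by second and third moves (the Whitney trick). So we need only consider loops, parallel pairs, series pairs, and the star $(-,-,+)$.

Loops and parallel pairs change nothing. In the other two cases, let $v$ be the extra vertex of $D$, let $1_v\in\Lambda$ be its indicator vector, and let $D'$ be the other diagram.

*Star.* Let $v$ be joined to the vertices $1,2,3$ with signs $-,-,+$. Put $y=x_v-x_1-x_2+x_3$. Then $\Lambda=\Lambda'\oplus\mathbb Z$ and $Q=Q'-y^2$. The map $c'\mapsto c=(c',\frac12)$ identifies $\mathcal S(D')$ with $\mathcal S(D)$. At lattice points,
$$f_c=f_{c'}-(y-\tfrac12)^2+\tfrac14 .\tag{7.2}$$

As $x_v$ increases, the slope of $f_c$ is always an even integer. It drops by $2$ at $x_v\equiv x_1$ and at $x_v\equiv x_2$, and rises by $2$ at $x_v\equiv x_3$ (mod $1$). Its net rise on any interval is at most $2$. So it never passes from a negative value to a positive one, and the superlevel sets on each fibre are intervals.

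Over an open simplex of $\Lambda'_{\mathbb R}$, the slopes and the order of the breakpoints are constant. The fibrewise maximum is attained at a fixed breakpoint, so it is affine on that simplex. At lattice points it equals $f_{c'}$, by (7.2). Hence it equals $f_{c'}$ everywhere, and Lemma 7.1(b) applies.

*Series pair.* Let $v$ have a $+$ edge to $u$ and a $-$ edge to $w$. If $u=w$, then $f_c$ is independent of $x_v$, and Lemma 7.1(b) applies. In passing to $D'$, the radical loses one dimension and $\nu$ gains one.

Suppose $u\ne w$. Then $Q(1_v)=0$ and $Q(1_v,x)=x_w-x_u$. Put $\Pi=\{x_u=x_w\}$, so that $\Lambda'=(\Lambda\cap\Pi)/\mathbb Z1_v$. The form $Q$ is the orthogonal sum of $Q'$ and a unimodular form of rank two and signature zero.

For $c\in\mathcal C(D)$ we have $Q(c,1_v)\in\mathbb Z$. So we may translate $c$ by $\Lambda$ into $\Pi$. Its projection $c'$ gives the identification of $\mathcal S(D)$ with $\mathcal S(D')$. On $\Pi$, the function $f_c$ is the pullback of $f_{c'}$.

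On any line in the direction $1_v$, the slopes of $f_c$ take at most two values, which are consecutive even integers. Their average is $2(x_w-x_u)$. Off $\Pi$, the function is therefore monotone and unbounded in both directions. So each $U_a$ meets each side of $\Pi$ in an open union of half-lines over a half-space, which is contractible. Parts (a) and (b) of Lemma 7.1 finish the proof. ∎

For a knot $K$, the form $Q$ is nondegenerate, and $H_K=H(D)\cong H_1(\Sigma(K))$ has odd order. The involution has a unique fixed point in $\mathcal S(D)$, which identifies $\mathcal S(D)$ with $H_K$. Define
$$d_K=d^+=d^-\colon H_K\to\mathbb Q .$$

Adding a small unknotted circle inside a black region does not change the graph. Hence, for the split union of $K$ with an $n$-component unlink $O^n$,
$$d^+=d^-=d_K,\qquad\nu+\dim\operatorname{rad}Q=n.\tag{7.3}$$

### 7.3. Band moves

**Proposition 7.3.** *Suppose that $n$ band moves turn a knot $K'$ into $K\sqcup O^n$. Then there is a subgroup $M\subset H_{K'}$ with $M^\perp\subset M$, and an isometry $M/M^\perp\cong H_K$, such that $d_{K'}|_M$ is the pullback of $d_K$.*

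*Proof.* Choose a diagram $D$ of $K'$ in which the bands are short, flat and disjoint. We may assume that they all cross white regions, since pushing a finger of the knot over a band reverses the colours around it.

Let $D_0$ be the resulting diagram of $K\sqcup O^n$. Its graph is obtained by identifying $n$ pairs of vertices. So its lattice is $\Lambda_0=\Lambda\cap\Pi$ for a rational subspace $\Pi$, and its form is $Q|_\Pi$.

The Euler characteristic of the black regions drops by $n$, so $\nu(D_0)=n-\operatorname{codim}\Pi$. By (7.3), the radical of $Q|_\Pi$ has dimension $\operatorname{codim}\Pi$. Thus $\Pi^\perp\subset\Pi$. It follows that restricting $Q$ to $\Pi$ lowers both $b^+$ and $b^-$ by $\operatorname{codim}\Pi$, and preserves the signature.

Let $c\in\mathcal C(D)\cap\Pi$. Then $f_c|_\Pi$ is the function (6.1) for $D_0$. Lemma 7.1(a), applied to $f_c$ and to $-f_c$, gives
$$d^-(D_0,c)\le d_{K'}(c)\le d^+(D_0,c).$$
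By (7.3), both outer terms equal $d_K(c)$.

It remains to describe which classes occur. Let $M$ be the image of $\Lambda^\#\cap\Pi$ in $H_{K'}$. It maps to $H(D_0)=H_K$, preserving linking forms. This map is onto, because integral functionals on the primitive sublattice $\Lambda_0$ extend to $\Lambda$. Its kernel is the image of $\Lambda^\#\cap\Pi^\perp$. This kernel is $M^\perp$, because the lattice dual to $\Lambda+(\Lambda^\#\cap\Pi)$ is $\Lambda+(\Lambda^\#\cap\Pi^\perp)$.

Any characteristic covector is even on the primitive isotropic lattice $\Lambda\cap\Pi^\perp$. Adding twice an integral covector makes it vanish there. So $\mathcal C(D)\cap\Pi$ is nonempty. Its image in $H_{K'}$ is a coset of $M$ that is stable under negation. Since the order is odd, this coset is $M$.

The map from this coset to $\mathcal S(D_0)$ is affine and commutes with negation. It is therefore the homomorphism above. ∎

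### 7.4. Proof of Theorem D

*Part (1).* A connected sum of diagrams gives a one-point union of graphs, and hence a direct sum of the functions (6.1). Mirroring negates them. Apply Lemma 7.1(c).

*Parts (2) and (3).* A smooth concordance from $K_0$ to $K_1$ can be arranged as births, then fusions, then fissions, then deaths [KSS]. Its middle level is a knot $K'$ to which Proposition 7.3 applies for both $K_0$ and $K_1$, with subgroups $M_0$ and $M_1$. In particular,
$$d_{K_0}(0)=d_{K'}(0)=d_{K_1}(0).$$

If $K_1$ is the unknot, then $M_1=M_1^\perp$ and $d_{K'}$ vanishes on $M_1$. So $d_{K_0}$ vanishes on the image of $M_0\cap M_1$ in $M_0/M_0^\perp$. This image is a metabolizer, because
$$(M_0\cap M_1)^\perp\cap M_0=M_0^\perp+(M_0\cap M_1).$$

For the last assertion of (2), consider the pretzel knot $P(-3,5,7)$. It has Alexander polynomial one, so it is topologically slice by Freedman's theorem. Up to mirroring, its graph is a triangle with signed edge multiplicities $5,7,-3$. Its form is
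$$Q(y,z)=5y^2+7z^2-3(y+z)^2=2(y-z)(y-2z).$$
This is even and unimodular of signature zero, so we may take $c=0$.

The edges of the triangulation have directions $(1,0)$, $(0,1)$ and $(1,-1)$. Consider the edge path
$$\dots,(2,0),(1,0),(0,1),(-1,1),(-1,0),(-2,0),\dots$$
Outside a compact set it agrees with the positive line $z=0$, so it is detected by (7.1). The values of $f_0$ at its vertices are $\dots,8,2,4,12,2,8,\dots$. Hence $d_K(0)\ge2$.

*Part (4).* An alternating knot has a diagram with all $\epsilon_e=+1$. Then $Q$ is positive definite, and
$$d_K(c)=\min f_c=\min_{x\in\Lambda}Q(x-c)-\frac r4 .$$
This is the formula of [OS, Theorem 3.4] for the correction terms, with the orientation reversed. ∎

**Remark.** Let $K$ be alternating and slice. The metabolizer in (3) gives a unimodular lattice containing $\Lambda$. By the last formula, all its characteristic vectors have square at least $r$. By Elkies' theorem [El], this lattice is $\mathbb Z^r$. This recovers Donaldson's lattice embedding obstruction for alternating knots. In particular, Lisca's proof of the slice–ribbon conjecture for two-bridge knots [Li] can be carried out without gauge theory or Floer homology.

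**Question.** Is the complex in Proposition 6.1 the completed $CF^-$ of the branched double cover, with $q=U$? In particular, is $2d_K(0)$ always the Manolescu–Owens invariant [MO], up to a universal sign?

## References

- [CK] S. Cautis, J. Kamnitzer, *Knot homology via derived categories of coherent sheaves I*, Duke Math. J. 142 (2008).
- [CS] J. Conway, N. Sloane, *Low-dimensional lattices VI*, Proc. Roy. Soc. London A 436 (1992).
- [Da] A. Daemi, *Abelian gauge theory, knots and odd Khovanov homology*, arXiv:1508.07650.
- [DLS] N. Dunfield, R. Lipshitz, D. Schütz, *Local equivalence and refinements of Rasmussen's s-invariant*, arXiv preprint (2023).
- [El] N. Elkies, *A characterization of the $\mathbb Z^n$ lattice*, Math. Res. Lett. 2 (1995).
- [GKMP] S. Gukov, V. Krushkal, L. Meier, D. Pei, *A new approach to (3+1)-dimensional TQFTs via topological modular forms*, preprint (2025).
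- [GL] C. Gordon, R. Litherland, *On the signature of a link*, Invent. Math. 47 (1978).
- [Kn] F. Knudsen, *The projectivity of the moduli space of stable curves II*, Math. Scand. 52 (1983).
- [KSS] A. Kawauchi, T. Shibuya, S. Suzuki, *Descriptions on surfaces in four-space I*, Math. Sem. Notes Kobe Univ. 10 (1982).
- [Li] P. Lisca, *Lens spaces, rational balls and the ribbon conjecture*, Geom. Topol. 11 (2007).
- [LPe] Y. Lekili, T. Perutz, *Arithmetic mirror symmetry for the 2-torus*, arXiv:1211.4632.
- [LPo] Y. Lekili, A. Polishchuk, *A modular compactification of $\mathcal M_{1,n}$ from $A_\infty$-structures*, J. Reine Angew. Math. 755 (2019).
- [MO] C. Manolescu, B. Owens, *A concordance invariant from the Floer homology of double branched covers*, IMRN (2007).
- [Mu1] D. Mumford, *Abelian Varieties*, Oxford University Press (1970).
- [Mu2] D. Mumford, *An analytic construction of degenerating abelian varieties over complete rings*, Compositio Math. 24 (1972).
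- [MW] J. Migdail, S. Wehrli, *Functoriality of odd and generalized Khovanov homology in $\mathbb R^3\times I$*, arXiv:2410.23455.
- [Né] A. Némethi, *Lattice cohomology of normal surface singularities*, Publ. RIMS 44 (2008).
- [NW] C. Necheles, S. Wehrli, *Odd annular Bar-Natan category and $\mathfrak{gl}(1|1)$*, arXiv:2206.01892.
- [ORS] P. Ozsváth, J. Rasmussen, Z. Szabó, *Odd Khovanov homology*, Algebr. Geom. Topol. 13 (2013).
- [OS] P. Ozsváth, Z. Szabó, *On the Heegaard Floer homology of branched double-covers*, Adv. Math. 194 (2005).
- [QY] H. Qiu, F. Ye, *Monopole triangle over integers*, arXiv:2606.29882.
- [SV] L. Schelstraete, P. Vaz, *Odd Khovanov homology and higher representation theory*, arXiv preprint (2023).
- [SVZ] D. Spyropoulos, R. S. Vidyarthi, C. Zhang, *Plane Floer homology and the odd Khovanov homology of 2-knots*, arXiv:2603.22033.
- [Vi] C. Viterbo, *Symplectic topology as the geometry of generating functions*, Math. Ann. 292 (1992).
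- [WW] H. Wang, B. Williams, *On weak Jacobi forms of rank two*, arXiv:2102.11190.
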